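\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[totalwidth=450pt,totalheight=650pt]{geometry}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Gf}{\mathfrak{G}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Gal}{Gal}
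\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{$W^*$-rigidity of Bost-Connes systems of simple algebras\\ over global fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
At high temperature, the Bost-Connes system of a global field generates an injective factor, which retains almost nothing of the field. We replace the field by a central simple algebra $B$ of degree $n\geqslant2$ over a global field of any characteristic, and assume that $B$ is indefinite. For $n-1<\beta\leqslant n$ the system has a unique KMS$_\beta$ state. We prove that the type III factor $M$ which it generates is a complete invariant of the algebra $B$, of the places at infinity, and of $\beta$. We also determine all isomorphisms between these factors: up to unitaries and scalar cocycles, they are given by ring isomorphisms and adelic translations. In particular the symmetry group of the system is recovered from $\Out(M)$. For $B=\Mat_2(\QQ)$ one obtains $\GL_2(\Aa_f)/\QQ^\times$, the automorphism group of the modular field. At low temperature the factors forget $\beta$, and determine $B$ exactly up to passage to the opposite algebra.
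\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

\paragraph*{Statement of the main results.}
Jacob \cite{Ja} attached to a function field $k$ and a place $\infty$ an analog of the system of Bost and Connes \cite{BC}. For $0<\beta\leqslant1$ it has a single KMS$_\beta$ state. By Neshveyev and Rustad \cite{NR}, this state generates the injective factor of type III$_{q^{-\beta d_\infty}}$, so the factor depends on one real number only. For number fields one always gets the injective factor of type III$_1$ \cite{N1}. Can the von Neumann algebra of an equilibrium state remember the arithmetic from which it was built? We show that it remembers everything, once the field is replaced by an indefinite simple algebra.

Let $k$ be a global field and $S$ a finite nonempty set of places containing the archimedean ones. Let $\OO$ be the ring of $S$-integers, $\Aa$ the ring of ad\`eles away from $S$, and $C$ the closure of $\OO^\times$ in $\Aa^\times$. Let $B$ be a central simple $k$-algebra of degree $n$, with a maximal $\OO$-order $R$. Put $B_\Aa=B\otimes_k\Aa$, and let $\hR$ be the closure of $R$ in $B_\Aa$. The group
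$$\Lambda=B^\times/\OO^\times\qquad\text{acts by left multiplication on}\qquad\Omega=B_\Aa/C.$$
The \emph{Bost-Connes system of $(B,S)$} is the corner of $C_0(\Omega)\rtimes_r\Lambda$ defined by $\hR/C$, with the flow
$$\sigma_t(fu_g)=(\N g)^{it}fu_g,\qquad \N g=\abs{\nrd g}_\Aa^{-1}.$$
If $B=k$ is a function field and $S=\{\infty\}$, this is Morita equivalent to the fixed-point algebra of Jacob's system under a finite group of symmetries, by \cite{NR}. If $B=\Mat_n(k)$, then $\hR$ is isomorphic to the character group of the $n\times n$ matrices of torsion points of a Hayes module.

For $\beta>n-1$ and $v\notin S$, let $\mu_{\beta,v}$ be the multiple of $\abs{\nrd x}_v^\beta\,d^\times x$ which gives mass $1$ to $R_v$. Let $\mu_\beta$ be the restricted product of these measures, and put
$$M_{B,S,\beta}=L^\infty(\Omega,\mu_\beta)\rtimes\Lambda.$$
This algebra does not depend on $R$. We call $(B,S)$ \emph{indefinite} if $B_w$ is not a division algebra for some $w\in S$. This forces $n\geqslant2$, and it holds for every matrix algebra of size at least $2$. An \emph{isomorphism} $(B,S)\to(B',S')$ is a ring isomorphism $B\to B'$ carrying $\OO$ onto $\OO'$. Anti-isomorphisms are defined in the same way.

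If $(B,S)$ is not indefinite, then $M_{B,S,\beta}$ is injective (Proposition \ref{injective}). Suppose that it is indefinite, and that $n-1<\beta\leqslant n$. There is then a unique KMS$_\beta$ state, and it generates the type III factor $M_{B,S,\beta}$ (Theorem \ref{hot}). Our main result (Theorem \ref{main}) is that, within this family,
$$M_{B,S,\beta}\simeq M_{B',S',\beta'}\quad\Longleftrightarrow\quad(B,S)\simeq(B',S')\ \text{ and }\ \beta=\beta'.$$
No state, flow or subalgebra is assumed to be preserved. For example, the factors attached to $\Mat_n(k)$ separate global fields with the same zeta function or the same ad\`ele ring. The factors attached to a cubic division algebra over $\QQ$ and to its opposite are not isomorphic.

Theorem \ref{main} also describes every isomorphism. It follows (Theorem \ref{out}) that
$$\Out(M_{B,S,\beta})=H^1\rtimes\Gf,\qquad 1\to B_\Aa^\times/\overline{k^\times}\to\Gf\to\Aut(B,S)/\Inn(B)\to1,$$
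where $H^1$ is the group of circle-valued cohomology classes of the action. For $B=\Mat_2(\QQ)$ and $S=\{\infty\}$ we get $\Gf=\GL_2(\Aa_f)/\QQ^\times$, the automorphism group of the field of modular functions \cite[Theorem 6.23]{Sh}. For $B=\Mat_n(k)$ over a function field and $S=\{\infty\}$, the center of $B_\Aa^\times/k^\times$ is the group $\Gal(k^{\mathrm{ab},\infty}/k)$ of Hayes' class field theory. Thus the symmetries which are broken at low temperature are intrinsic to the high temperature factor.

For $\beta>n$, the extremal states generate II$_\infty$ factors. These do not depend on $\beta$, and they determine $(B,S)$ exactly up to isomorphism or anti-isomorphism (Theorem \ref{cold}). Lastly, we deduce that the space of two-dimensional $\QQ$-lattices of Connes and Marcolli yields a continuum of actions of $\PGL_2(\RR)$ on the injective III$_1$ factor, no two of which are cocycle conjugate (Corollary \ref{CM}).

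\paragraph*{Outline.}
Section 1 collects the arithmetic input, and Section 2 classifies the KMS$_\beta$ states for $\beta>n-1$.

In Section 3 we show that isomorphisms respect the Cartan subalgebra $L^\infty(\Omega)$. Central sequences coming from large primes single out a finite subalgebra $N$, generated by the Cartan subalgebra and the arithmetic group $R^\times/\OO^\times$. Inside $N$, the Cartan subalgebra is located through the dynamics of this group on projective spaces.

In Section 4 we study the resulting orbit equivalence. On each ergodic component of the arithmetic group, it comes from an isomorphism of congruence completions. Reduction modulo large primes turns this into an isomorphism or anti-isomorphism of rings. A comparison of product measures then gives $\beta=\beta'$ and excludes anti-isomorphisms. Section 5 draws the conclusions.

\paragraph*{Literature on reconstruction and rigidity.}
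Global fields are determined by the topological dynamics underlying their Bost-Connes systems \cite{CLMS}. Number fields are determined by the Bost-Connes $C^*$-algebra (Kubota and Takeishi \cite{KT}) and by the adelic crossed product (Bruce and Takeishi \cite{BT}). Bruce and Li \cite{BL} recover semisimple $\QQ$-algebras from the topological groupoids of their orders. These arguments use ideals, $K$-theory or continuous cocycles, and they do not survive the passage to the weak closure. The systems of Connes and Marcolli \cite{CM} contain an archimedean symmetric space, which makes their factors injective. Our systems omit it, as the original system of \cite{BC} does.

On the von Neumann side, the closest work is that of Boutonnet, Ioana and Peterson \cite{BIP}, who proved $W^*$-strong rigidity for measure preserving profinite actions of $\SL_d(\mathbb Z)$, $d\geqslant3$, and that of Ioana \cite{Io} on orbit equivalences of profinite actions with spectral gap. Subsection \ref{prox} adapts the argument of \cite{BIP}, which builds on Ozawa and Popa \cite{OP}. Subsection \ref{profinite} is Ioana's argument. The use of spectral gap in an inductive limit is an idea of Popa \cite{P2}. Section 2 follows the method of Laca, Larsen and Neshveyev \cite{LLN1,LLN2}. The new steps are the passage from a type III factor to its arithmetic fibers, the reconstruction of the ring in all characteristics, and the gluing of the fibers, which recovers the temperature and all the isomorphisms.

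\paragraph*{Remarks.}
We do not treat $\beta\leqslant n-1$, and we do not compute the group $H^1$. The one deep external input is property $(\tau)$, recalled as (F4) below.

\paragraph*{Notations.}
For $v\notin S$, we write $\pi_v$ for a uniformizer and $\F_v$ for the residue field, of cardinality $q_v$. A superscript $1$, as in $B^1$ or $\hR^1$, denotes the elements of reduced norm $1$. If $F$ is a finite set of places, then $B_F=\prod_{v\in F}B_v$. An element $x\in B_\Aa$ is \emph{regular} if every $x_v$ is invertible. A prime always refers to a second pair $(B',S')$, and never to a commutant.

\section{Simple algebras and their arithmetic groups}

\subsection{Review}\label{review}

Put $\Gamma=R^\times/\OO^\times$. Let $G$ be the closure of $R^\times$ in $\hR^\times$, divided by $C$. Then $\Gamma$ is a dense subgroup of the profinite group $G$. The map
\begin{equation}\label{proper}
\Gamma\longrightarrow\prod_{w\in S}B_w^\times/k_w^\times\quad\text{is proper.}
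\end{equation}
Indeed, $\gamma\in\Gamma$ is determined by the $\OO$-linear automorphism $\Ad\gamma$ of $R$, and $\OO$ is discrete in $\prod_{w\in S}k_w$.

From now on, \emph{all pairs $(B,S)$ are indefinite}, except in Proposition \ref{injective}. We use the following facts.
\begin{itemize}
\item[(F1)] $B^1$ is dense in $B^1_\Aa$ (strong approximation), and $R^1$ is a lattice in $B_S^1$. See \cite[II.6.8 and I.3.2]{Ma}.
\item[(F2)] For $v\notin S$, the reduced norm maps $B_v^\times$ onto $k_v^\times$ and $R_v^\times$ onto $\OO_v^\times$. The group $k^+=\nrd B^\times$ consists of the elements which are positive at the real places where $B$ ramifies. See \cite[Chapters X and XI]{We}.
\item[(F3)] For any $B$, the measure $\abs{\nrd x}_v^\beta d^\times x$ is finite on $R_v$ when $\beta>n-1$. If $R_v=\Mat_n(\OO_v)$, if $R_v^\times$ has volume $1$, and if $\omega$ is an unramified unitary character of $k_v^\times$, then \cite[Chapter X]{We}
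$$\int_{R_v}\omega(\nrd x)\abs{\nrd x}_v^\beta\,d^\times x=\prod_{j=0}^{n-1}\bigl(1-\omega(\pi_v)q_v^{j-\beta}\bigr)^{-1}.$$
\item[(F4)] Let $\mathbf G=\SL_1(B)$, and let $w$ be a place where $B_w$ is not a division algebra. The group $B_w^1$ has no almost invariant vectors in the orthogonal complement of the constants in $L^2(\mathbf G(k)\backslash\mathbf G(\Aa_k))$. This is due to Clozel \cite{Cl} for number fields. For function fields, see Mohammadi and Tamam \cite[Theorem 1.2]{MT}.
\end{itemize}

Let $L$ be the closure of $B^\times$ in $B_\Aa^\times$. By (F1) and (F2), $L=\nrd^{-1}(\overline{k^+})$. So $L$ is normal, and
$$\Cc=B_\Aa^\times/L=\Aa^\times/\overline{k^+}$$
is a compact abelian group. By weak approximation, its characters are restrictions to $\Aa^\times$ of id\`ele class characters of $k$.

Since $\OO^\times$ is finitely generated, $\OO^\times R^1$ has finite index in $R^\times$, and $C$ has finite $n$-torsion. Hence $\hR^1\to G$ has open image and finite kernel, and the image of $R^1$ has finite index in $\Gamma$.

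\subsection{Three lemmas}

The first lemma is a form of the Borel density theorem.

\begin{lemma}\label{borel}
Let $w\in S$ be such that $B_w$ is not a division algebra. Let $W$ be an algebraic representation of $\SL_1(B)$ over a finite extension of $k_w$, with no invariant line. Then $\PP(W)$ carries no $R^1$-invariant probability measure. This applies to $W=B_w/k_w$ with the conjugation action.
\end{lemma}
\begin{proof}
Averaging such a measure over $B_S^1/R^1$ gives a $B_w^1$-invariant probability measure $m$. Let $u(t)=1+tx$ with $x\in B_w$ and $x^2=0$. For $y\in W\setminus\{0\}$, the vector $u(t)y$ is a polynomial in $t\in k_w$. Its leading coefficient is fixed by all the $u(s)$, and spans the limit of the line $[u(t)y]$ as $t\to\infty$. By dominated convergence, $m$ is supported on the fixed points of $u$. The groups $u(k_w)$ generate an infinite normal subgroup of $B_w^1$, which is therefore Zariski dense. So the support of $m$ consists of invariant lines, a contradiction.

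For the last assertion, recall that $\SL_n$ is perfect. An invariant line in $\Mat_n$ modulo scalars would thus be fixed pointwise. If $x$ spans it, then $g\mapsto gxg^{-1}-x$ is a homomorphism to the scalars. It is trivial, so $x$ is a scalar.
\end{proof}

\begin{lemma}\label{gap}
The group $\Gamma$ has no almost invariant vectors in $L^2(G)\ominus\mathbb C1$.
\end{lemma}
\begin{proof}
By (F1), the representation of $B_S^1$ induced from the $R^1$-module $L^2(\hR^1)$ is $L^2(\mathbf G(k)\backslash\mathbf G(\Aa_k))$. Induction from a lattice preserves the existence of almost invariant vectors. So (F4) gives the assertion for $R^1$ acting on $\hR^1$. The image $G^1$ of $\hR^1$ is open and normal in $G$, so $R^1$ has no almost invariant vectors in $L^2(G)\ominus L^2(G/G^1)$. Finally, $\Gamma$ is transitive on the finite set $G/G^1$.
\end{proof}

\begin{lemma}\label{trace}
Let $\Delta$ be a subgroup of finite index in $R^1$. The reduced traces of the elements of $\Delta$ generate the field $k$, and $\Delta$ spans $B$ over $k$.
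\end{lemma}
\begin{proof}
The closure of $\Delta$ is open in $\hR^1$, so it contains $\prod_{v\notin S\cup F}\SL_n(\OO_v)$ for some finite $F$. The second assertion follows, since $\SL_n(\OO_v)$ spans $\Mat_n(k_v)$.

The trace maps $\SL_n(\OO_v)$ onto $\OO_v$. So the field $k_0$ generated by the traces is dense in any finite product of fields $k_v$ with $v\notin S\cup F$. In particular $k_0$ is infinite, and $[k:k_0]<\infty$. Take a place $u$ of $k_0$ which lies below no place of $S\cup F$. The completion $k_{0,u}$ is closed and dense in $\prod_{v\mid u}k_v$, whose dimension over $k_{0,u}$ is $[k:k_0]$. Hence $k=k_0$.
\end{proof}

\section{KMS$_\beta$ equilibrium states for $\beta>n-1$}

\subsection{Scaling measures}

Fix $\beta>n-1$. A Radon measure $\mu$ on $B_\Aa$ is \emph{scaling} if $\mu(gE)=(\N g)^{-\beta}\mu(E)$ for all $g\in B^\times$ and all Borel sets $E$. By continuity, the identity then holds for all $g\in L$. In particular $\mu$ is $C$-invariant, and we also view it as a measure on $\Omega$. The measure $\mu_\beta$ satisfies the identity for all $g\in B_\Aa^\times$.

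\begin{lemma}\label{regular}
Every scaling measure $\mu$ is carried by the regular elements.
\end{lemma}
\begin{proof}
Fix $v\notin S$, and write $B_v=\Mat_m(D)$ with $D$ a division algebra of degree $d=n/m$. Choose $a\in k^+$ with $\abs a_v<1$ which is a unit at all other places outside $S$. Choose $g\in L$ with $\nrd g=a$ and $g_u\in R_u^\times$ for $u\neq v$. Restrict $\mu$ to $B_v\times\prod_{u\neq v}R_u$ and project to $B_v$. We get a $B_v^1$-invariant Radon measure $\nu$, which $g_v$ multiplies by $\abs a_v^\beta$. It suffices to show that the matrices of rank $j<m$ form a $\nu$-null set.

Such a matrix is a product $x=yr$, where $y$ consists of $j$ independent columns of $x$, and $r$ is unchanged when $x$ is multiplied on the left by an invertible matrix. Fix the positions of these columns, restrict $r$ to a compact set, and push $\nu$ forward by $x\mapsto y$. We get an invariant Radon measure on the $m\times j$ matrices of rank $j$. These form a single orbit of $B_v^1$, since $j<m$. So the measure is a multiple of the additive Haar measure, which $g_v$ multiplies by $\abs a_v^{dj}$. As $dj\leqslant n-1<\beta$, the multiple is zero.
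\end{proof}

Regular points of $\Omega$ have trivial stabilizer in $\Lambda$. Hence KMS$_\beta$ states correspond bijectively and affinely to scaling measures with $\mu(\hR)=1$; see \cite[Theorem 1.3]{N2} and \cite[\S2]{LLN1}. The state attached to $\mu$ generates the corner of $L^\infty(\Omega,\mu)\rtimes\Lambda$ defined by $\hR/C$.

If $\mu$ is scaling and $g\in B_\Aa^\times$, put $\mu^g(E)=(\N g)^\beta\mu(gE)$. This is again a scaling measure, and it depends only on the class of $g$ in $\Cc$.

\begin{lemma}\label{average}
The average $\int_\Cc\mu^g\,dg$ is a multiple of $\mu_\beta$.
\end{lemma}
\begin{proof}
The average satisfies the scaling identity for all $g\in B_\Aa^\times$. Restrict it to $B_F\times\prod_{v\notin S\cup F}R_v$ and project to $B_F$. By Lemma \ref{regular}, the result is carried by the single orbit $B_F^\times$, so it is a multiple of $\prod_{v\in F}\mu_{\beta,v}$. The multiple is the mass of $\hR$, which does not depend on $F$.
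\end{proof}

\subsection{High temperature $n-1<\beta\leqslant n$}

\begin{lemma}\label{eigen}
Let $n-1<\beta\leqslant n$ and $t\in\RR$. Let $f\in L^\infty(B_\Aa,\mu_\beta)$ be nonzero, with $f(gx)=(\N g)^{it}f(x)$ for all $g\in B^\times$. Then $f$ is constant, and so $(\N g)^{it}=1$ on $B^\times$.
\end{lemma}
\begin{proof}
The compact group $\Cc$ acts on the space of such functions by $(g\cdot f)(x)=(\N g)^{it}f(g^{-1}x)$. Decomposing under its characters, we may assume that $f(gx)=\omega(\nrd g)f(x)$ for all $g\in B_\Aa^\times$, where $\omega$ is the restriction of a unitary id\`ele class character.

Let $f_F$ be the function on $B_F$ obtained by integrating $f$ over $\prod_{v\notin S\cup F}R_v$. By equivariance, $f_F(x)=c_F\,\omega(\nrd x)$ with $\abs{c_F}\leqslant\norm f_\infty$. Take $F$ so large that $B$ and $\omega$ are unramified outside $S\cup F$. For $v\notin S\cup F$, (F3) gives
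$$c_F=c_{F\cup\{v\}}\prod_{j=0}^{n-1}\frac{1-q_v^{j-\beta}}{1-\omega(\pi_v)q_v^{j-\beta}}.$$
Each factor has modulus at most $1$. Since $\beta\leqslant n$, the factor $j=n-1$ has modulus at most $1-\frac12(1-\re\omega(\pi_v))q_v^{-1}$. If $\omega\neq1$, then $L(s,\omega)$ has no pole at $s=1$, so $\sum_v(1-\re\omega(\pi_v))q_v^{-1}=\infty$. Hence $c_F=0$, and $f=0$ by martingale convergence. Therefore $\omega=1$. Then the $f_F$ are all equal to one constant, and so is $f$.
\end{proof}

\begin{theo}\label{hot}
For $n-1<\beta\leqslant n$, the Bost-Connes system of $(B,S)$ has a unique KMS$_\beta$ state. Its von Neumann algebra is isomorphic to $M_{B,S,\beta}$, which is a non-injective factor of type \textup{III}.
\end{theo}
\begin{proof}
By Lemma \ref{eigen} with $t=0$, the measure $\mu_\beta$ is ergodic. So any scaling measure dominated by it is a multiple of it. Let $\mu$ be scaling. By Lemma \ref{average}, $\int_U\mu^g\,dg$ is a multiple of $\mu_\beta$ for every neighborhood $U$ of $1$ in $\Cc$. Shrinking $U$, we see that $\mu$ is a multiple of $\mu_\beta$.

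The action on $(\Omega,\mu_\beta)$ is free and ergodic, so $M_{B,S,\beta}$ is a factor. By Lemma \ref{eigen}, its Connes invariant $T$ consists of the $t$ such that $(\N g)^{i\beta t}=1$ on $B^\times$. This is not all of $\RR$, so the factor is of type III and is isomorphic to its nonzero corners. The corner defined by $\hR/C$ contains $L^\infty(\hR/C)\rtimes\Gamma$ with expectation. Here $\Gamma$ preserves a probability measure and is not amenable, by Lemma \ref{borel}. So the factor is not injective.
\end{proof}

\subsection{Low temperature $\beta>n$}

\begin{prop}\label{coldstates}
For $\beta>n$, the group $\Cc$ permutes the extremal KMS$_\beta$ states simply transitively. Each of them generates a factor isomorphic to
$$L^\infty(L/C)\rtimes\Lambda\simeq\bigl(L^\infty(G)\rtimes\Gamma\bigr)\,\overline\otimes\,B(\ell^2).$$
\end{prop}
\begin{proof}
By (F3), $\sum_v\mu_{\beta,v}(R_v\setminus R_v^\times)<\infty$. So $\mu_\beta$ is carried by $B_\Aa^\times$, and by Lemma \ref{average} so is every scaling measure. Such a measure is $(\N x)^{-\beta}$ times a left $L$-invariant measure. The extremal ones are therefore carried by single cosets of $L$.

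Conversely, each coset gives a scaling measure. The mass it assigns to $\hR$ is a locally constant and integrable function on $\Cc$, hence is finite. Each coset meets $\hR$ in infinitely many $G$-orbits, so the corresponding corner of $L^\infty(L/C)\rtimes\Lambda$ is infinite. Lastly, $G$ is compact and open in $L/C$, and $\Lambda\cap G=\Gamma$.
\end{proof}

\section{Recovering the Cartan subalgebra}

In this section and the next, the inverse temperatures satisfy $n-1<\beta\leqslant n$ and $n'-1<\beta'\leqslant n'$.

\subsection{The filtration by finite sets of places}

Let $X\subset\hR/C$ be the set of regular $x$ which are \emph{primitive}, meaning that $x_v\notin\pi_vR_v$ for all $v$. Its measure is $\prod_v(1-q_v^{-n\beta})>0$. Let $\mu$ be the normalized restriction of $\mu_\beta$ to $X$, and $\Rc$ the orbit relation of $\Lambda$ restricted to $X$. The reason for using $X$ is that $aX\cap X=\emptyset$ for $a\in k^\times\setminus\OO^\times$.

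Let $Q=1_XM_{B,S,\beta}1_X$. It has the Cartan subalgebra $A=L^\infty(X)$ and the state $\varphi=\mu\circ E_A$. The compact group $G$ acts freely on $X$ and preserves $\mu$. So we may identify $(X,\mu)$ with $G\times(Y,\nu)$, and we let $\pi:X\to Y$ be the projection. The finite algebra
$$N=A\rtimes\Gamma=\bigl(L^\infty(G)\rtimes\Gamma\bigr)\,\overline\otimes\,Z,\qquad Z=L^\infty(Y,\nu),$$
has center $Z$ and lies in the centralizer of $\varphi$.

For a finite set $F$ of places outside $S$, let $\Rc_F\subset\Rc$ be the subrelation defined by the $g\in B^\times$ which lie in $R_v^\times$ for all $v\notin S\cup F$. Let $N_F\subset Q$ be its von Neumann algebra. The $N_F$ increase, their union is weakly dense, and $N_\emptyset=N$. The center $Z_F=L^\infty(Y_F)$ of $N_F$ is contained in $Z$.

\begin{lemma}\label{filtration}
The commutant of $Z$ in $Q$ is $N$. Outside a null set, the map $Y\to Y_F$ is countable-to-one.
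\end{lemma}
\begin{proof}
The algebra $Z$ contains all functions of the coset $\hR^\times x$. If $x$ is regular, $g\in B^\times$ and $gx\in\hR^\times x$, then $g\in R^\times$. This gives the first assertion.

Partition $X$ according to the coset $\prod_{v\in F}R_v^\times x_v$. There are countably many pieces, and they are $\Gamma$-invariant. By the same argument, $\Rc_F$ and $\Rc_\emptyset$ agree on each piece. So $Z$ and $Z_F$ agree on each piece.
\end{proof}

The same partition settles the remaining half of our dichotomy.

\begin{prop}\label{injective}
If $(B,S)$ is not indefinite, then $M_{B,S,\beta}$ is injective for every $\beta>n-1$.
\end{prop}
\begin{proof}
By (\ref{proper}), $\Gamma$ is finite. Define $\Rc_F$ on the regular points of $\hR/C$. It has finite classes on each piece of the above partition. So the orbit relation on $\hR/C$ is an increasing union of smooth relations, and is amenable. The translates of $\hR/C$ cover $\Omega$.
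\end{proof}

\subsection{Central sequences and the subalgebra $N$}

The aim of this subsection is to show that a corner of $N$ is intrinsic to $Q$. We write $\norm x_\varphi=\varphi(x^*x)^{1/2}$, and $E_Z$ for the $\varphi$-preserving expectation onto $Z$.

\begin{lemma}\label{gapQ}
There are a finite set $\Sigma\subset\Gamma$ and $\kappa>0$ such that, for all $x\in Q$,
$$\norm{x-E_Z(x)}_\varphi\leqslant\kappa\sum_{\gamma\in\Sigma}\norm{u_\gamma xu_\gamma^*-x}_\varphi.$$
\end{lemma}
\begin{proof}
Conjugation gives a unitary representation of $\Gamma$ on $L^2(Q,\varphi)=\bigoplus_{g\in\Lambda}H_g$, in which $\gamma H_g=H_{\gamma g\gamma^{-1}}$. By Lemma \ref{gap}, there are no almost invariant vectors in $H_1\ominus L^2(Z)$, where $H_1=L^2(G)\otimes L^2(Y)$.

By the choice of $X$, we have $H_g=0$ if $g\neq1$ is a scalar. Any other $g\neq1$ defines a point of $\PP(B_w/k_w)$, equivariantly for conjugation. Almost invariant vectors in $\bigoplus_{g\neq1}H_g$ would thus give, in the limit, an invariant probability measure on this projective space. This contradicts Lemma \ref{borel}.
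\end{proof}

\begin{prop}\label{link}
Identify $Q$ with $Q'$ by an arbitrary isomorphism. There is a nonzero partial isometry $V\in Q$ such that
$$V^*V\in N,\qquad VV^*\in N',\qquad VNV^*=VV^*N'VV^*.$$
\end{prop}
\begin{proof}
We work in the standard representation of $Q$. Let $\xi$ and $\xi'$ be the vectors of the natural cone representing $\varphi$ and $\varphi'$. The left action of $Z'$ commutes with the right action of $Z$. Let $P$ be their joint spectral measure on $Y'\times Y$.

\emph{Step 1. For every $\varepsilon>0$ there is an $F$ such that $\norm{z-E_Z(z)}_\varphi\leqslant\varepsilon$ for all unitaries $z\in Z'_F$.} Let $F_j$ be an increasing exhaustion, and let $z_j\in Z'_{F_j}$ be unitaries. Let $x\in Q$ and $x_0\in\bigcup_FN'_F$. For large $j$, the unitary $z_j$ commutes with $x_0$. Also $z_j\xi'=\xi'z_j$. Hence
$$\norm{(z_jx-xz_j)\xi'}\leqslant2\norm{(x-x_0)\xi'}.$$
Since $\xi'$ is separating, the bounded sequence $z_jx-xz_j$ tends strongly to $0$. Apply this to $x=u_\gamma$ for $\gamma\in\Sigma$, and use Lemma \ref{gapQ}.

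\emph{Step 2. There is a Borel set $D\subset Y'\times Y$ with countable fibers over $Y$ such that $P(D)\xi=\xi$.} Disintegrate the measure $\langle P(\cdot)\xi,\xi\rangle$ over $(Y,\nu)$ into probability measures $m_y$ on $Y'$. For $z'\in Z'$ and $z\in Z$ we have $\langle z'\xi z,\xi\rangle=\varphi(z'z)$, so
$$E_Z(z')(y)=\int z'\,dm_y.$$
Take $\varepsilon$ and $F$ as in Step 1, and let $\bar m_y$ be the image of $m_y$ on $Y'_F$. For a finite Borel partition $(I_i)$ of $Y'_F$, apply Step 1 to $\sum_i\pm1_{I_i}$ and average over the signs. This gives
$$\int_Y\sum_i\bar m_y(I_i)^2\,d\nu(y)\geqslant1-\varepsilon^2.$$
Refining the partition, we see that the atomic part of $\bar m_y$ has average mass at least $1-\varepsilon^2$. The measure $\int m_y\,d\nu$ is absolutely continuous with respect to $\nu'$. So by Lemma \ref{filtration}, the same bound holds for the atomic part of $m_y$. As $\varepsilon$ is arbitrary, almost every $m_y$ is purely atomic. Take $D=\{(y',y):m_y(\{y'\})>0\}$.

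\emph{Step 3.} Exchange the roles of the two systems and apply the modular conjugation. We obtain a Borel set $D'$ with countable fibers over $Y'$ such that $P(D')\xi'=\xi'$. Then
$$\langle P(D\cap D')\xi,\xi'\rangle=\langle\xi,\xi'\rangle>0,$$
because both states are faithful. By the Lusin-Novikov theorem, $D\cap D'$ is a countable union of graphs of Borel partial bijections. So some vector $\eta\neq0$ has its spectral measure on the graph of a bijection $f:Y_1\to Y_1'$. The two marginals of this measure are absolutely continuous. After shrinking $Y_1$ to where their densities are positive, $f$ is a nonsingular isomorphism.

We now have $\eta=1_{Y_1'}\eta1_{Y_1}$ and $z'\eta=\eta\,(z'\circ f)$ for $z'\in L^\infty(Y_1')$. Let $V\in Q$ be the partial isometry in the polar decomposition of $\eta$. Uniqueness of this decomposition gives $z'V=V(z'\circ f)$ for unitary $z'$, hence for all $z'$. It follows that $VNV^*$ commutes with $Z'$ and that $V^*N'V$ commutes with $Z$. We conclude by Lemma \ref{filtration}.
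\end{proof}

\subsection{The Cartan subalgebra of $N$}\label{prox}

In this subsection, $Y$ and $Y'$ may be arbitrary standard probability spaces. We put $A=L^\infty(G\times Y)$ and $N=A\rtimes\Gamma$, with trace $\varphi$, and likewise for $N'$.

Let $\vartheta:pNp\to p'N'p'$ be an isomorphism of nonzero corners. A \emph{reduction} of $\vartheta$ is an isomorphism of corners $x\mapsto b'^*\vartheta(bxb^*)b'$, where $b\in pN$ and $b'\in p'N'$ are nonzero partial isometries with $\vartheta(bb^*)=b'b'^*$.

\begin{prop}\label{cartan}
Some reduction of $\vartheta$ is defined between corners $pNp$ and $p'N'p'$ with $p\in A$ and $p'\in A'$, and maps $Ap$ onto $A'p'$.
\end{prop}
\begin{proof}
\emph{Step 1. Normalization.} By comparison of central traces, we may pass to a reduction for which $p\in A$, the central trace of $p$ is bounded below on its central support $z$, and $p'=1_{U'}\otimes z'$ with $U'$ an open subgroup of $G'$ and $z'\in Z'$. Let $\Dc=\vartheta^{-1}(A'p')$. It is maximal abelian in $pNp$.

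Choose open normal subgroups $U'_l$ of $U'$ decreasing to $1$. For each $l$, the cosets of $U_l'$ give a finite partition $(e_{l,i})_i$ of $p$ in $\Dc$. Together with $Zp$, these projections generate $\Dc$. Let $\mathcal U$ be the group generated by the unitaries of $\Dc$ and by the $\vartheta^{-1}(u_\gamma p')$ for $\gamma\in\Gamma'\cap U'$. It generates $pNp$, and it permutes the projections $(e_{l,i})_i$ for each $l$.

\emph{Step 2. A central functional.} Let $\rho(x)$ denote right multiplication by $x$ on $L^2(N)$. Fix a free ultrafilter, along which the limits in $l$ and $r$ defining $\psi$ and $\Psi$ are taken. For $a\in B(L^2(N))$, put
$$\psi(a)=\lim_l\sum_i\langle ae_{l,i},e_{l,i}\rangle.$$
Then $\psi(x)=\psi(\rho(x))=\varphi(px)$ for $x\in N$. Moreover $\psi$ is invariant under conjugation by $u^*\rho(u)$ for $u\in\mathcal U$. For a bounded sequence $a=(a_r)$ of operators, put $\Psi(a)=\lim_r\psi(a_r)$. Let $\mathcal B$ be the $C^*$-algebra of bounded sequences such that $\norm{[a_r,\rho(x)]}\to0$ for every $x$ in the algebraic crossed product $A\rtimes_{\mathrm{alg}}\Gamma$. It contains $N$, viewed as constant sequences.

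For $a\in\mathcal B$ and $x,y\in N$, we have
\begin{equation}\label{commute}
\Psi\bigl(\rho(x)a\rho(y)\bigr)=\Psi\bigl(a\rho(x)\rho(y)\bigr).
\end{equation}
Indeed, this is clear for $x$ in the algebraic crossed product, and both sides are $\norm\cdot_2$-continuous in $x$ by the Cauchy-Schwarz inequality. Since $\Psi$ vanishes on $1-p$ and $1-\rho(p)$, we deduce for $u\in\mathcal U$ that
$$\Psi(a)=\Psi\bigl(\rho(u)\,u^*au\,\rho(u^*)\bigr)=\Psi\bigl(u^*au\,\rho(p)\bigr)=\Psi(u^*au).$$
So $\Psi(ua)=\Psi(au)$. By linearity and $\norm\cdot_2$-continuity, $\Psi(xa)=\Psi(ax)$ for all $x\in pNp$.

Choose finitely many partial isometries $b_1=p,b_2,\dots,b_m\in N$ with $b_j^*b_j\leqslant p$ and $\sum_jb_jb_j^*=z$. The functional
$$\widetilde\Psi(a)=\sum_j\Psi(b_j^*ab_j)$$
on $\mathcal B$ dominates $\Psi$. Inserting $z=\sum_ib_ib_i^*$ shows that $\widetilde\Psi(xa)=\widetilde\Psi(ax)$ for all $x\in N$.

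\emph{Step 3. Tightness.} Let $\ell^\infty(\Gamma)$ act diagonally on $L^2(N)=\bigoplus_\gamma u_\gamma L^2(A)$. It commutes with $A$ and with $\rho(A)$. We claim that $\psi(1_\Phi)>0$ for some finite set $\Phi\subset\Gamma$.

Let $w\in S$ be such that $B_w$ is not a division algebra, and let $E/k_w$ be a finite extension splitting $B$. Let $1\leqslant j<n$, and give $W=\bigwedge^jE^n$ its standard norm. For $\gamma\in\Gamma$, acting projectively on $W$, put
$$d(\gamma)=\log\bigl(\norm\gamma^2/\norm{\gamma\wedge\gamma}\bigr).$$
This equals $\log(s_j/s_{j+1})$, where $s_1\geqslant\dots\geqslant s_n$ are the singular values of $\gamma$ on $E^n$. Choose a unit vector $y\in W$ with $\norm{\gamma y}=\norm\gamma$, and put $\ell(\gamma)=[\gamma y]\in\PP(W)$. For fixed $g,h\in\Gamma$, there is a constant $c$ such that for all $\gamma$,
\begin{equation}\label{attract}
\abs{d(g\gamma h)-d(\gamma)}\leqslant c,\qquad\operatorname{dist}\bigl(\ell(g\gamma h),g\ell(\gamma)\bigr)\leqslant ce^{-d(\gamma)}.
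\end{equation}
For the second inequality, note that $g^{-1}\ell(g\gamma h)=[\gamma y_1]$ for a unit vector $y_1$ with $\norm{\gamma y_1}$ comparable to $\norm\gamma$. The distance from $[\gamma y_1]$ to $[\gamma y]$ is $\norm{\gamma y\wedge\gamma y_1}/(\norm{\gamma y}\norm{\gamma y_1})$, which is $O(e^{-d(\gamma)})$.

For $f\in C(\PP(W))$ and $r\geqslant1$, define $f_r\in\ell^\infty(\Gamma)$ by
$$f_r(\gamma)=\min\bigl(1,d(\gamma)/r\bigr)\,f(\ell(\gamma)).$$
Using (\ref{attract}) separately for $d(\gamma)\leqslant\sqrt r$ and $d(\gamma)>\sqrt r$, we get
$$\sup_\gamma\abs{f_r(g\gamma h)-(f\circ g)_r(\gamma)}\xrightarrow{r\to\infty}0.$$
Taking $g=1$ shows that $(f_r)\in\mathcal B$. Taking $h=1$ shows that $f\mapsto\widetilde\Psi((f_r))$ is a $\Gamma$-invariant finite measure on $\PP(W)$. By Lemma \ref{borel}, this measure is zero. With $f=1$, we get $\lim_r\psi(\min(1,d/r))=0$.

There are finitely many pairs $(w,j)$. So for some $r$, the set $\Phi$ on which all the corresponding functions $d$ are smaller than $r$ satisfies $\psi(1_\Phi)>0$. This set is bounded in $B_w^\times/k_w^\times$ for each $w$ as above. At the other places of $S$, this group is compact. Hence $\Phi$ is finite by (\ref{proper}).

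\emph{Step 4. Intertwining.} The restriction of $1_\Phi$ to $L^2(pNp)$ is a projection of finite trace in the basic construction $\langle pNp,e_{Ap}\rangle$, and it commutes with $Zp$. The positive contractions $a_l=\sum_ie_{l,i}1_\Phi e_{l,i}$ have the same trace. Their weak limit $a$ along the ultrafilter has finite trace and commutes with $\Dc$. It is nonzero, since $\langle ap,p\rangle=\psi(1_\Phi)$.

We now apply Popa's conjugacy theorem for maximal abelian subalgebras of a finite von Neumann algebra (\cite[Theorem A.1]{P1}, \cite[Appendix C]{Va}). It states that the existence of such an $a$ gives a nonzero partial isometry $b\in pNp$ with $bb^*\in\Dc$, $b^*b\in Ap$ and $b^*\Dc b=Ab^*b$. The reduction defined by $b$ and $b'=\vartheta(bb^*)$ has the required property.
\end{proof}

Combining Propositions \ref{link} and \ref{cartan}, we obtain the main result of this section.

\begin{coro}\label{theta}
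Identify $Q$ with $Q'$ by an arbitrary isomorphism. There are non-null sets $E\subset X$ and $E'\subset X'$, a nonsingular isomorphism $\Theta:E\to E'$, and a partial isometry $V\in Q$ from $1_E$ to $1_{E'}$ with $VaV^*=a\circ\Theta^{-1}$ for $a\in L^\infty(E)$. The map $\Theta$ carries $\Rc|_E$ onto $\Rc'|_{E'}$. For almost every $y$ such that the fiber $E_y\subset G$ is non-null, $\Theta$ restricts to an orbit equivalence from $E_y$ onto a non-null fiber of $E'$, for the actions of $\Gamma$ and $\Gamma'$.
\end{coro}
\begin{proof}
A reduction of $\Ad V$ is again implemented by a partial isometry of $Q$. So we may assume that $\Ad V$ matches corners of $A$, of $N$ and of $Q$ with corners of $A'$, of $N'$ and of $Q'$. By Feldman and Moore \cite{FM}, the induced map $\Theta$ matches $\Rc$ with $\Rc'$, and $\Gamma$-orbits with $\Gamma'$-orbits. It also matches the centers of the corners of $N$ and $N'$, so it disintegrates over $Y$ and $Y'$.
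\end{proof}

\section{From orbit equivalence to arithmetic}

\subsection{Orbit equivalences of the fibers}\label{profinite}

The next lemma is due to Ioana \cite[Theorem A and its proof]{Io}. We include the argument, because we need the formula for the orbit equivalence.

\begin{lemma}\label{ioana}
Let $\Theta_0$ be a nonsingular isomorphism between non-null sets $E_0\subset G$ and $E_0'\subset G'$, which matches $\Gamma$-orbits with $\Gamma'$-orbits. There are open subgroups $G_1\subset G$ and $G_1'\subset G'$, a topological isomorphism $\delta:G_1\to G_1'$ with $\delta(\Gamma\cap G_1)=\Gamma'\cap G_1'$, and $h\in G'$, such that
$$\Theta_0(\gamma x)\in\Gamma'\delta(x)h$$
for almost all $x\in G_1$ and all $\gamma\in\Gamma$ with $\gamma x\in E_0$.
\end{lemma}
\begin{proof}
Extend $\Theta_0$ to $G$ by first moving each point into $E_0$ by a measurably chosen element of $\Gamma$. On a conull set, $\Theta_0(x)\in\Gamma'\Theta_0(y)$ if and only if $x\in\Gamma y$. Put $c(\gamma,x)=\Theta_0(\gamma x)\Theta_0(x)^{-1}\in\Gamma'$.

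By Lemma \ref{gap}, there are a finite set $\Sigma\subset\Gamma$ and $\varepsilon>0$ with the following property. If a measurable map $G\to G'$ agrees with each of its $\Sigma$-translates outside a set of measure $\varepsilon$, then it is constant on a set of measure $>9/10$. Indeed, otherwise the preimage of some Borel set would be almost invariant, with measure between $1/10$ and $9/10$.

Since $\Gamma'$ is countable, there is an open subgroup $G_1$ such that, for $t\in G_1$ and $\gamma\in\Sigma$, we have $c(\gamma,xt)=c(\gamma,x)$ outside a set of measure $\varepsilon$. Where this equality holds, the map $x\mapsto\Theta_0(x)^{-1}\Theta_0(xt)$ takes the same value at $x$ and at $\gamma x$. So this map equals a constant $\delta_0(t)$ on a set of measure $>9/10$. Three such sets always meet, so $\delta_0$ is a homomorphism. It is measurable, hence continuous.

By Fubini's theorem, there is a generic $x_0$ such that $\Theta_0(x_0t)=\Theta_0(x_0)\delta_0(t)$ for a proportion $>9/10$ of the $t\in G_1$. Choose $t_0\in\Gamma x_0\cap G_1$, and put $h=\Theta_0(x_0)\delta_0(t_0)^{-1}$ and $\delta=\Ad h\circ\delta_0$. Then
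$$G_*=\{x\in G_1:\Theta_0(x)\in\Gamma'\delta(x)h\}$$
has relative measure $>9/10$. For $\gamma\in\Gamma\cap G_1$, the set $\gamma G_*\cap G_*$ is non-null, which gives $\delta(\gamma)\in\Gamma'$. Hence $G_*$ is invariant under $\Gamma\cap G_1$, and is conull in $G_1$.

It follows that $\Gamma'\delta(G_1)h$ is non-null, so the compact group $\delta(G_1)$ is open. If $\delta(t)\in\Gamma'$, then $\Theta_0(tx)\in\Gamma'\Theta_0(x)$ for almost all $x\in G_1$, so $t\in\Gamma$. In particular $\ker\delta$ is countable, hence finite. Shrink $G_1$ so that $\delta$ is injective.
\end{proof}

\subsection{Reconstruction of the ring}

For a ring isomorphism $\alpha$, put $\alpha^\natural(g)=\alpha(g)$. For a ring anti-isomorphism, put $\alpha^\natural(g)=\alpha(g)^{-1}$. In both cases $\alpha^\natural$ is an isomorphism of unit groups. When $\alpha$ goes from $B$ to $B'$, we use it to identify the places of $k$ with those of $k'$, and we extend it to the completions.

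\begin{prop}\label{ring}
Let $\delta$ be as in Lemma \ref{ioana}. There is an isomorphism or anti-isomorphism $\alpha:(B,S)\to(B',S')$ such that $\delta$ is induced by $\alpha^\natural$ on an open subgroup of $\hR^1$.
\end{prop}
\begin{proof}
By the end of Subsection \ref{review}, we may shrink $G_1$ and regard $\delta$ as an isomorphism $U\to U'$ between open subgroups of $\hR^1$ and $\hR'^1$. It maps a finite index subgroup $\Delta$ of $R^1\cap U$ onto a finite index subgroup $\Delta'$ of $R'^1\cap U'$.

\emph{Step 1. Finite quotients.} For $F$ large enough, $U=U_F\times\prod_{v\notin S\cup F}\SL_n(\OO_v)$, where $U_F$ has an open normal pronilpotent subgroup. A continuous surjection from this product onto a non-abelian finite simple group factors through one factor. So, with finitely many exceptions, the kernels of such surjections are exactly the kernels of the reduction maps $U\to\PSL_n(\F_v)$. The same holds for $U'$.

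Hence $\delta$ induces a bijection $v\mapsto v'$ between cofinite sets of places, together with isomorphisms $\PSL_n(\F_v)\to\PSL_{n'}(\F'_{v'})$ compatible with $\delta$. The orders of these groups tend to infinity. By the classification of such isomorphisms \cite[Chapter IV]{Di}, we have $n=n'$. Moreover, for almost all $v$, the isomorphism is induced by $\alpha_v^\natural$ for a ring isomorphism or anti-isomorphism $\alpha_v:\Mat_n(\F_v)\to\Mat_n(\F'_{v'})$.

\emph{Step 2. Ultraproducts.} Fix a free ultrafilter on these places. Let $\KK$ and $\KK'$ be the ultraproducts of the $\F_v$ and of the $\F'_{v'}$. Reduction modulo $v$ gives embeddings $k\subset\KK$ and $B\subset\Mat_n(\KK)$, compatible with reduced traces, and likewise for $B'$. The $\alpha_v$ define an isomorphism or anti-isomorphism $\alpha:\Mat_n(\KK)\to\Mat_n(\KK')$. For $\gamma\in\Delta$ we have
$$\delta(\gamma)=\lambda(\gamma)\,\alpha^\natural(\gamma),$$
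where $\lambda$ is a character with values in the $n$-th roots of unity of $\KK'$. Replace $\Delta$ by $\ker\lambda$, and $\Delta'$ by its image. Then $\delta=\alpha^\natural$ on $\Delta$, so $\alpha(\Delta)=\Delta'$. The map $\alpha$ commutes with traces. By Lemma \ref{trace}, $\alpha(k)=k'$ and $\alpha(B)=B'$.

\emph{Step 3. The places at infinity.} Suppose that $w\in S'\setminus S$. Then $w$ is non-archimedean. Let $J$ be a compact open subgroup of $B_w^1$, and put $U_J=\{x\in U:x_w\in J\}$. The group $\Delta'\cap\delta(U_J)$ lies in $\alpha^\natural(J)$ at the place $w$. Its index in the congruence subgroup $R'^1\cap\delta(U_J)$ is bounded independently of $J$.

If $B'_w$ is not a division algebra, this is impossible, since a lattice in $B'^1_{S'}$ is unbounded in each noncompact factor. If $B_w'$ is a division algebra, then $(B',S'\setminus\{w\})$ is indefinite. By (F1), the congruence subgroup is then dense in $B_w'^1$. So the index of $J$ in $B_w^1$ is bounded independently of $J$, which is absurd.

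Thus $S'\subset S$, and $S=S'$ by symmetry. So $\alpha(\OO)=\OO'$, and $\alpha$ extends to a homeomorphism $B_\Aa\to B'_{\Aa'}$. By continuity, $\delta=\alpha^\natural$ on the closure of $\Delta$, which is open.
\end{proof}

\subsection{Gluing the fibers and recovering the temperature}

Let $\Theta:E\to E'$ be as in Corollary \ref{theta}. Put $\mathcal P=\prod_{v\notin S}B_v^\times/k_v^\times$, an unrestricted product, and let $[x]\in\mathcal P$ be the class of a regular element $x$. For an isomorphism or anti-isomorphism $\alpha:(B,S)\to(B',S')$, define a measurable map
$$r_\alpha:E\to\mathcal P',\qquad r_\alpha(x)=\alpha^\natural([x])^{-1}[\Theta x].$$

\begin{lemma}\label{constant}
For some $\alpha$, the map $r_\alpha$ is constant on a non-null set $E_1\subset E$. For almost all $x\in E_1$ and all $g\in B^\times$ with $gx\in E_1$, we have $\Theta(gx)\in k'^\times\alpha^\natural(g)\Theta(x)$.
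\end{lemma}
\begin{proof}
Apply Lemma \ref{ioana} and Proposition \ref{ring} to a non-null fiber $E_y$, with base point $x_y$. Since $\Gamma$ and $\Gamma'$ are countable, there are $\alpha$, $c\in B'^\times$ and $h\in\mathcal P'$ such that
$$[\Theta(tx_y)]=c\,\alpha^\natural([t])\,h$$
for $t$ in a non-null subset of $E_y$. Replacing $\alpha$ by $\Ad c\circ\alpha$, we find that $r_\alpha$ is constant on this subset.

There are only countably many maps $\alpha$. So for one of them, the set of $(t,t_0,y)$ with $r_\alpha(tx_y)=r_\alpha(t_0x_y)$ has positive measure. Fixing a suitable $t_0$, we obtain a non-null set $E_1$ on which $r_\alpha(x)$ depends only on $\pi(x)$.

Let $g\in B^\times$ and $c\in B'^\times$. Suppose that the set $E_2$ of $x\in E_1$ with $gx\in E_1$ and $\Theta(gx)=c\,\Theta(x)$ is non-null. Put $b=[c^{-1}\alpha^\natural(g)]$. On $E_2$ we have
\begin{equation}\label{conj}
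\alpha^\natural([x])^{-1}\,b\,\alpha^\natural([x])=r_\alpha(x)\,r_\alpha(gx)^{-1}.
\end{equation}
Let $U\subset\hR^1$ be an open subgroup with $gUg^{-1}\subset\hR^1$. If $t\in U$, then $\pi(tx)=\pi(x)$ and $\pi(gtx)=\pi(gx)$. So if $x$ and $tx$ both lie in $E_2$, the right side of (\ref{conj}) is the same at these two points, and $b$ commutes with $\alpha^\natural([t])$. This happens for a non-null set of $t$. These $t$ generate an open subgroup, which is Zariski dense at every place. Hence $b=1$.

This proves the second assertion. By (\ref{conj}), it also shows that $r_\alpha$ is $\Rc$-invariant on $E_1$. By ergodicity, $r_\alpha$ is constant there.
\end{proof}

\begin{prop}\label{formula}
We have $\beta=\beta'$. There are an isomorphism $\alpha:(B,S)\to(B',S')$ and $h\in B'^\times_{\Aa'}$ such that $\Theta(x)=\alpha(x)h$ on a non-null set.
\end{prop}
\begin{proof}
By Lemma \ref{constant}, $[\Theta x]=\alpha^\natural([x])\bar h$ on $E_1$, for some $\bar h\in\mathcal P'$. In particular $n=n'$. If $n=2$, composing with the canonical involution of $B$ turns an anti-isomorphism into an isomorphism, and changes $\alpha^\natural$ only by scalars. So we may assume that $\alpha$ is an isomorphism or that $n\geqslant3$.

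The image of $\mu$ in $\mathcal P$ is a product measure $\prod_v\lambda_v$. Let $\tilde\lambda_v$ be the image of $\lambda_v$ under $x\mapsto\alpha^\natural(x)\bar h_v$. As $\Theta$ is nonsingular, $\prod_v\tilde\lambda_v$ and $\prod_v\lambda'_v$ are not mutually singular. By Kakutani's criterion \cite{Ka}, the squared Hellinger distances between $\tilde\lambda_v$ and $\lambda'_v$ are summable. Thus, for any Borel sets $I_v$,
\begin{equation}\label{kakutani}
\sum_v\Bigl(\tilde\lambda_v(I_v)^{1/2}-\lambda'_v(I_v)^{1/2}\Bigr)^2<\infty.
\end{equation}

For almost all $v$, we have $R_v=\Mat_n(\OO_v)$ and $\alpha(R_v)=R_v'$. For $0\leqslant j<n$, let $I_v^j\subset\PGL_n(k_v)$ be the double coset under $\PGL_n(\OO_v)$ of the diagonal matrix with $j$ entries $\pi_v$ and $n-j$ entries $1$. The sets $I_v^1$ and $I_v^{n-1}$ each consist of $(q_v^n-1)/(q_v-1)$ cosets. So (F3) gives, as $q_v\to\infty$,
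$$\lambda_v(I_v^0)\to1,\qquad\lambda_v(I_v^1)\sim q_v^{\,n-1-\beta},\qquad\lambda_v(I_v^{n-1})\sim q_v^{\,n-1-(n-1)\beta}.$$
Apply (\ref{kakutani}) to the sets $I_v'^0$. It shows that $I_v'^0\bar h_v$ meets $I_v'^0$ for almost all $v$. So $\bar h_v\in\PGL_n(\OO'_v)$ for almost all $v$, and $\bar h$ lifts to an element $h\in B'^\times_{\Aa'}$.

Next apply (\ref{kakutani}) to the sets $I_v'^1$. The preimage of $I_v'^1$ under $\alpha^\natural$ is $I_v^1$ if $\alpha$ is an isomorphism, and $I_v^{n-1}$ if it is an anti-isomorphism. Put $\beta_1=\beta$ in the first case and $\beta_1=(n-1)\beta$ in the second. If $\beta_1\neq\beta'$, the general term of (\ref{kakutani}) is asymptotic to
$$q_v^{\,n-1-\min(\beta_1,\beta')}\geqslant q_v^{-1},$$
and the series diverges. Hence $\beta_1=\beta'$. In the second case we would have $\beta'>(n-1)^2>n$, since $n\geqslant3$. So $\alpha$ is an isomorphism, and $\beta=\beta'$.

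It remains to lift the formula. On $E_1$, write $\Theta(x)=\zeta(x)\alpha(x)h$ with $\zeta(x)\in(\prod_vk_v'^\times)/C'$. Both $\Theta(x)$ and $\alpha(x)h$ are primitive at almost every place, so $\zeta(x)\in\Aa'^\times/C'$. By Lemma \ref{constant}, $\zeta(gx)\in k'^\times\zeta(x)$. The subgroup $k'^\times C'$ is closed in $\Aa'^\times$, because its group of integral units is $C'$. By ergodicity, $\zeta$ is constant modulo $k'^\times$. So $\zeta$ takes countably many values, and it is constant on a non-null set. Absorb this constant into $h$.
\end{proof}

\section{Classification of the factors and of their isomorphisms}

\subsection{High temperature}

Let $\alpha:(B,S)\to(B',S')$ be an isomorphism, and let $h\in B'^\times_{\Aa'}$. The map $x\mapsto\alpha(x)h$ sends $\mu_\beta$ to a multiple of $\mu'_\beta$, and is equivariant for $\alpha:\Lambda\to\Lambda'$. So it induces an isomorphism
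$$\theta_{\alpha,h}:M_{B,S,\beta}\to M_{B',S',\beta}.$$
A measurable cocycle $c:\Lambda\times\Omega\to\mathbb T$ induces an automorphism $\theta_c$ of $M_{B,S,\beta}$, which fixes $L^\infty(\Omega)$ and multiplies $u_g$ by $c(g,\cdot)$. By \cite{FM}, every automorphism fixing $L^\infty(\Omega)$ pointwise has this form, and $\theta_c$ is inner exactly when $c$ is a coboundary.

\begin{theo}\label{main}
Let $(B,S)$ and $(B',S')$ be indefinite, of degrees $n$ and $n'$. Let $n-1<\beta\leqslant n$ and $n'-1<\beta'\leqslant n'$. Then $M_{B,S,\beta}\simeq M_{B',S',\beta'}$ if and only if $(B,S)\simeq(B',S')$ and $\beta=\beta'$. Every isomorphism between these factors has the form
$$\Ad u\circ\theta_{\alpha,h}\circ\theta_c,$$
with $u$ a unitary and $\alpha$, $h$, $c$ as above.
\end{theo}
\begin{proof}
We have just seen that the conditions are sufficient. Let $\theta$ be an isomorphism. The factors are of type III, so after an inner perturbation we have $\theta(1_X)=1_{X'}$. Corollary \ref{theta} and Proposition \ref{formula} then give $\beta=\beta'$, together with $\alpha$ and $h$.

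Put $\theta_1=\theta_{\alpha,h}^{-1}\circ\theta$. The same two results give a nonzero projection $e\in L^\infty(\Omega)$ and a partial isometry $V\in M_{B,S,\beta}$ from $\theta_1(e)$ to $e$, such that $V\theta_1(a)V^*=a$ for $a\in L^\infty(\Omega)e$. The action is ergodic of type III, so there is an isometry $s$ with $ss^*=e$ and $sL^\infty(\Omega)s^*=L^\infty(\Omega)e$. Then $u_1=s^*V\theta_1(s)$ is a unitary, and for $a\in L^\infty(\Omega)$,
$$u_1\theta_1(a)u_1^*=s^*V\theta_1(sas^*)V^*s=a.$$
Hence $\Ad u_1\circ\theta_1=\theta_c$ for some cocycle $c$.
\end{proof}

The transformations $x\mapsto\alpha(x)h$ of $\Omega$, with $\alpha\in\Aut(B,S)$ and $h\in B_\Aa^\times$, form a group. It contains $\Lambda$ as a normal subgroup, since $gx=(\Ad g)(x)\,g$. Let $\Gf$ be the quotient.

\begin{theo}\label{out}
Let $(B,S)$ be indefinite and $n-1<\beta\leqslant n$. Then
$$\Out(M_{B,S,\beta})=H^1(\Lambda\curvearrowright\Omega,\mathbb T)\rtimes\Gf,$$
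and there is an exact sequence
$$1\to B_\Aa^\times/\overline{k^\times}\to\Gf\to\Aut(B,S)/\Inn(B)\to1.$$
\end{theo}
\begin{proof}
We first claim that if $\alpha(x)h=gx$ on a non-null subset of $\Omega$, with $g\in B^\times$, then $\alpha=\Ad g$ and $h\in gC$. Replacing $(\alpha,h)$ by $(\Ad g^{-1}\circ\alpha,g^{-1}h)$, we may assume that $g=1$. Comparing the equation at $x$ and at $tx$, we get $\alpha(t)\in Ct$ for a non-null set of $t\in\hR^1$, hence on an open subgroup. The scalar factor lies in the finite $n$-torsion of $C$, so $\alpha(t)=t$ on a smaller open subgroup. By Lemma \ref{trace}, $\alpha$ is the identity. Then $h\in C$, which proves the claim.

The claim shows that the class of $\alpha$ modulo inner automorphisms is well defined on $\Gf$, and that the kernel is $B_\Aa^\times/k^\times C$. As $k^\times C=\overline{k^\times}$, this gives the exact sequence.

The automorphisms $\theta_{\alpha,h}$ define a homomorphism $\Gf\to\Out(M_{B,S,\beta})$, whose image normalizes $H^1$. By Theorem \ref{main}, this image and $H^1$ generate $\Out(M_{B,S,\beta})$. If $\theta_{\alpha,h}=\Ad u\circ\theta_c$, then $u$ normalizes $L^\infty(\Omega)$. So $x\mapsto\alpha(x)h$ preserves almost every $\Lambda$-orbit, and by the claim it is trivial in $\Gf$.
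\end{proof}

\subsection{Low temperature, and the space of $\QQ$-lattices}

\begin{theo}\label{cold}
Let $(B,S)$ and $(B',S')$ be indefinite, and let $\beta>n$ and $\beta'>n'$. An extremal KMS$_\beta$ state of the first system and an extremal KMS$_{\beta'}$ state of the second generate isomorphic factors if and only if $(B,S)$ and $(B',S')$ are isomorphic or anti-isomorphic.
\end{theo}
\begin{proof}
We use Proposition \ref{coldstates}. If $\alpha$ is an isomorphism or an anti-isomorphism, then $\alpha^\natural$ maps the pair $\Lambda\subset L/C$ onto $\Lambda'\subset L'/C'$. So the factors are isomorphic. Conversely, an isomorphism of the factors gives an isomorphism between corners of $L^\infty(G)\rtimes\Gamma$ and $L^\infty(G')\rtimes\Gamma'$. Apply Proposition \ref{cartan} with $Y$ and $Y'$ reduced to a point, then Lemma \ref{ioana} and Proposition \ref{ring}.
\end{proof}

For $1<\beta\leqslant2$, the von Neumann algebra of the space of two-dimensional $\QQ$-lattices, up to commensurability and real scaling, is
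$$P_\beta=L^\infty\bigl(\PGL_2(\RR)\times\Mat_2(\Aa_f),\,\mathrm{Haar}\times\mu_\beta\bigr)\rtimes\GL_2(\QQ).$$
It is a factor of type III$_1$ by \cite[Theorem 3.1]{N1}. It is injective, because $\GL_2(\mathbb Z[1/m])$ acts properly on $\PGL_2(\RR)\times\prod_{p\mid m}\GL_2(\QQ_p)$ for every $m$. The group $\PGL_2(\RR)$ acts on $P_\beta$ by right translations.

\begin{coro}\label{CM}
For $1<\beta\leqslant2$, these actions of $\PGL_2(\RR)$ on the injective factor of type \textup{III}$_1$ have pairwise non-isomorphic crossed products. In particular, no two of them are cocycle conjugate.
\end{coro}
\begin{proof}
The crossed product is $\bigl(L^\infty(\Mat_2(\Aa_f),\mu_\beta)\rtimes\GL_2(\QQ)\bigr)\,\overline\otimes\,B(\ell^2)$. Since $\pm1$ acts freely, this is isomorphic to $M_{\Mat_2(\QQ),\{\infty\},\beta}$. Apply Theorem \ref{main}.
\end{proof}

\addcontentsline{toc}{section}{References}
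\begin{thebibliography}{99}\small

\bibitem{BC} J.-B. Bost and A. Connes, Hecke algebras, type III factors and phase transitions with spontaneous symmetry breaking in number theory, \emph{Selecta Math.} 1 (1995).

\bibitem{BIP} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{BL} C. Bruce and X. Li, Algebraic actions II. Groupoid rigidity, arXiv:2301.04459.

\bibitem{BT} C. Bruce and T. Takeishi, Constructing number field isomorphisms from $*$-isomorphisms of certain crossed product $C^*$-algebras, arXiv:2203.08690.

\bibitem{Cl} L. Clozel, D\'emonstration de la conjecture $\tau$, \emph{Invent. Math.} 151 (2003).

\bibitem{CM} A. Connes and M. Marcolli, From physics to number theory via noncommutative geometry. Part I: Quantum statistical mechanics of $\QQ$-lattices, arXiv:math/0404128.

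\bibitem{CLMS} G. Cornelissen, X. Li, M. Marcolli and H. Smit, Reconstructing global fields from dynamics in the abelianized Galois group, \emph{Selecta Math.} 25 (2019).

\bibitem{Di} J. Dieudonn\'e, \emph{La g\'eom\'etrie des groupes classiques}, third edition, Springer, 1971.

\bibitem{FM} J. Feldman and C. C. Moore, Ergodic equivalence relations, cohomology, and von Neumann algebras II, \emph{Trans. Amer. Math. Soc.} 234 (1977).

\bibitem{Io} A. Ioana, Orbit equivalence and Borel reducibility rigidity for profinite actions with spectral gap, \emph{J. Eur. Math. Soc.} 18 (2016).

\bibitem{Ja} B. Jacob, Bost-Connes type systems for function fields, \emph{J. Noncommut. Geom.} 1 (2007).

\bibitem{Ka} S. Kakutani, On equivalence of infinite product measures, \emph{Ann. of Math.} 49 (1948).

\bibitem{KT} Y. Kubota and T. Takeishi, Reconstructing the Bost-Connes semigroup actions from $K$-theory, \emph{Adv. Math.} 366 (2020).

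\bibitem{LLN1} M. Laca, N. S. Larsen and S. Neshveyev, Phase transition in the Connes-Marcolli $\GL_2$-system, \emph{J. Noncommut. Geom.} 1 (2007).

\bibitem{LLN2} M. Laca, N. S. Larsen and S. Neshveyev, On Bost-Connes type systems for number fields, \emph{J. Number Theory} 129 (2009).

\bibitem{Ma} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MT} A. Mohammadi and N. Tamam, Property $(\tau)$ in positive characteristic, arXiv:2202.03470.

\bibitem{N1} S. Neshveyev, Von Neumann algebras arising from Bost-Connes type systems, \emph{Int. Math. Res. Not.} (2011).

\bibitem{N2} S. Neshveyev, KMS states on the $C^*$-algebras of non-principal groupoids, \emph{J. Operator Theory} 70 (2013).

\bibitem{NR} S. Neshveyev and S. Rustad, Bost-Connes systems associated with function fields, \emph{J. Noncommut. Geom.} 8 (2014).

\bibitem{OP} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra, \emph{Ann. of Math.} 172 (2010).

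\bibitem{P1} S. Popa, On a class of type II$_1$ factors with Betti numbers invariants, \emph{Ann. of Math.} 163 (2006).

\bibitem{P2} S. Popa, On the classification of inductive limits of II$_1$ factors with spectral gap, \emph{Trans. Amer. Math. Soc.} 364 (2012).

\bibitem{Sh} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.

\bibitem{Va} S. Vaes, Rigidity results for Bernoulli actions and their von Neumann algebras (after Sorin Popa), \emph{Ast\'erisque} 311 (2007).

\bibitem{We} A. Weil, \emph{Basic number theory}, third edition, Springer, 1974.

\end{thebibliography}

\end{document}
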